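\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
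\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Co}{Co}

\begin{document}

\title[Special values and periods of the first kind]{On special values of elliptic modular forms and periods of the first kind}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a linear independence theorem for periods of abelian varieties over fields of transcendence degree one. Its one-dimensional case is Chudnovsky's theorem. We deduce that, apart from two explicit families of exceptions, a field of definition of a complex abelian variety and its periods of the first kind generate a field of transcendence degree at least two. This gives an algebraic independence result for values of modular forms at any two non-isogenous points of the upper half plane. At CM points it yields the classical counterpart, for two points, of theorems of Chang and of Chen and Gezmi\c{s} on Drinfeld modular forms. We also obtain Shimura's conjecture on period symbols for quartic CM fields.
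\end{abstract}

\maketitle

\section{Introduction}

\subsection{Elliptic modular forms at two points}
Let $\cH$ be the complex upper half plane. By \emph{a meromorphic arithmetic modular form} we mean a quotient of two modular forms for a congruence subgroup of $\mathrm{SL}_2(\ZZ)$, both having algebraic Fourier coefficients. The value of such a form of weight $w$ at a CM point $\alpha$ is an algebraic multiple of $(\omega/\pi)^w$, where $\omega$ is a period of an elliptic curve over $\oQ$ with complex multiplication by $\QQ(\alpha)$. For $w\neq0$, Grothendieck's period conjecture therefore predicts that non-zero values at CM points from $n$ different imaginary quadratic fields are algebraically independent. The case $n=1$ goes back to Schneider, and linear independence in weight one follows from the work of Wolfart and W\"ustholz \cite{WW85}.

This prediction is the model for a line of results in positive characteristic. Chang \cite{Cha12} proved its analogue for Drinfeld modular forms of rank two. Chen and Gezmi\c{s} \cite{CG25} treated arbitrary rank, under a hypothesis on the CM fields. Both proofs rest on the Galois theory of $t$-motives, which is not available in characteristic zero.

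In this article we return to the classical problem and prove the case $n=2$. It comes from a statement in which the points need not be CM, or even algebraic. Let $E_4$ and $E_6$ be the Eisenstein series of level one with constant term $1$.

\begin{theorem}\label{T:modular}
The following statements hold.
\begin{enumerate}
\item If $\tau_1,\tau_2\in\cH$ lie in different $\GL_2^+(\QQ)$-orbits, then
\[
\trdeg_{\QQ}\QQ\big(\tau_1,E_4(\tau_1),E_6(\tau_1),\tau_2,E_4(\tau_2),E_6(\tau_2)\big)\geq2.
\]
\item For every $\tau\in\cH$, we have $\trdeg_{\QQ}\QQ\big(\pi,\tau,E_4(\tau),E_6(\tau)\big)\geq2$.
\item Let $f_1,f_2$ be meromorphic arithmetic modular forms of non-zero weights and let $\alpha_1,\alpha_2$ be CM points with $\QQ(\alpha_1)\neq\QQ(\alpha_2)$. If $f_1(\alpha_1)$ and $f_2(\alpha_2)$ are defined and non-zero, then they are algebraically independent.
\end{enumerate}
\end{theorem}

For instance, $E_4(i)$ and $E_6(e^{2\pi i/3})$ are algebraically independent. By comparison, the theorems of Chudnovsky \cite{Chu84} and Nesterenko \cite{Nes96} on values of Eisenstein series concern a single point, and they include the quasi-modular form $E_2$.

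\subsection{Periods of the first kind and period symbols}
Leaving out $E_2$ means leaving out the quasi-periods. For curves of genus $g$ over $\oQ$, Vasil'ev \cite{Vas96} found two algebraically independent numbers among the periods of any $g+1$ of the $2g$ basic integrals of the first and second kind. We refer the reader to Grinspan \cite{Gri02} and Tosi \cite{Tos23} for extensions. There are only $g$ integrals of the first kind, and our second result shows that they almost always suffice.

We call an abelian variety \emph{exceptional} if it is isogenous to a power of an elliptic curve, or to a power of an abelian surface whose endomorphism algebra is a quaternion algebra over $\QQ$.

\begin{theorem}\label{T:firstkind}
Let $A\neq0$ be an abelian variety over an arbitrary subfield $k_0$ of $\CC$, and let $\Omega$ be the set of periods of the forms in $H^0(A,\Omega^1_{A/k_0})$. Then $\trdeg_{\QQ}k_0(\Omega,\pi)\geq2$. If $A_{\CC}$ is not exceptional, then
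\[
\trdeg_{\QQ}k_0(\Omega)\geq2\qquad\text{and}\qquad\trdeg_{\QQ}k_0(\pi^{-1}\Omega)\geq2.
\]
\end{theorem}

In particular, non-zero periods of two non-isogenous CM elliptic curves over $\oQ$ are algebraically independent.

For a CM field $K\subset\CC$, let $p_K$ be Shimura's period symbol (see \S4.3). Shimura \cite[p.~319]{Shi80} conjectured that the numbers $p_K(\sigma,\id)$, with $\sigma$ running through a CM type, are algebraically independent. A function field version was proved by Brownawell, Chang, Papanikolas and Wei \cite{BCPW22}. The following is a special case of Theorem~\ref{T:CM}, which applies to CM fields of every degree.

\begin{theorem}\label{T:Shimura}
Shimura's conjecture holds for every quartic CM field.
\end{theorem}

\subsection{Periods over fields of transcendence degree one}
All of the above results are deduced from one linear independence theorem. Let $A$ be an abelian variety over an algebraically closed field $k\subset\CC$. We say that $\gamma\in H_1(A(\CC),\QQ)$ \emph{generates} $A$ if it does not lie in the homology of a proper abelian subvariety. We consider the $k$-vector space
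\[
\Per(\gamma):=\Big\{\int_\gamma\omega\ \Big|\ \omega\in H^1_{\dR}(A/k)\Big\}\subset\CC.
\]
Our main theorem, which is restated in dual form as Theorem~\ref{T:dual}, reads as follows.

\begin{theorem}\label{T:main}
Let $k\subset\CC$ be an algebraically closed field with $\trdeg_{\QQ}k\leq1$. Let $A$ be an abelian variety of dimension $g$ over $k$ and assume that $\gamma$ generates $A$. Then
\[
\dim_k\big(k\pi+\Per(\gamma)\big)\geq g+1.
\]
\end{theorem}

\begin{remark}
For $g=1$, this is Chudnovsky's theorem \cite{Chu84} that two of $g_2$, $g_3$, $\omega/\pi$, $\eta/\pi$ are algebraically independent. For $k=\oQ$, the dimension equals $2g+1$ by W\"ustholz \cite{Wus89}. In transcendence degree one, the bound $g+1$ is attained for every $g$ which is a power of two (Remark~\ref{R:sharp}).
\end{remark}

\begin{remark}
Our method does not reach three or more CM points. The recent preprint \cite{Joi26} quotes as an input an announced theorem on the algebraic independence of CM periods in general. That theorem would contain the CM consequences stated here. We have not examined its proof and make no use of it. Theorem~\ref{T:main}, Theorem~\ref{T:firstkind} and the first two parts of Theorem~\ref{T:modular} are not covered by it, since they allow transcendental moduli.
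\end{remark}

We now describe the proof. A polarization turns $\gamma$ into a rational cohomology class $x$. If the theorem fails, then $x$ is a complex linear combination of a small number of de Rham classes over $k$. We build an auxiliary function from their quasi-periodic functions and apply Gelfond's criterion. This framework is Chudnovsky's, and two further points make it work with so few classes.

First, a polynomial of degree $L$ in quasi-periodic functions usually has poles of order $L$. Using derivatives of a single theta function, we obtain polynomials of degree $L$ whose pole order $N$ is only a power of $\log L$. For elliptic curves, such spaces of functions occur in Hodge--Arakelov theory \cite{Moc02}. An isogeny reduces the zero estimate for them to that of Philippon \cite{Phi86}.

Second, since $x$ is rational, the size of our function along a suitable hyperplane is periodic in all but one of the $2g$ real directions of $\Lie A$. The number of conditions which make it small on a slab of width $R$ is thus linear in $R$, while the resulting bound is of the form $\exp(-NR^2/4)$. We impose these conditions by the box principle, in the manner of Waldschmidt \cite{Wal81}.

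The paper is organized as follows. In \S2, we collect the facts on periods, theta functions and transcendence that we need. In \S3, we prove Theorem~\ref{T:main}. In \S4, we deduce Theorems~\ref{T:firstkind}, \ref{T:modular} and~\ref{T:Shimura}, in this order.

\section{Preliminaries and Background}
Throughout, $k$ is an algebraically closed subfield of $\CC$ and $A$ is an abelian variety of dimension $g$ over $k$. All endomorphisms and abelian subvarieties of $A_\CC$ are then defined over $k$. A $k$-basis $\partial_1,\dots,\partial_g$ of $\Lie A$ gives an identification $A(\CC)=\CC^g/\Lambda$, and we write $\partial_v:=\sum v_i\partial_i$ for $v\in k^g$. Our reference for complex abelian varieties is \cite{BL04}.

\subsection{Cohomology classes and periods}
We identify $H^1_{\dR}(A/k)\otimes_k\CC$ with $H^1(A(\CC),\CC)=\Hom(\Lambda,\CC)$. A polarization of $A$ induces perfect alternating forms $\langle\,,\rangle_{\mathrm B}$ on $H^1(A(\CC),\QQ)$ and $\langle\,,\rangle_{\dR}$ on $H^1_{\dR}(A/k)$. By the Riemann relations, the holomorphic forms make up an isotropic subspace, and over $\CC$ we have
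\begin{equation}\label{E:Riemann}
\langle\,,\rangle_{\mathrm B}=2\pi i\,\langle\,,\rangle_{\dR}.
\end{equation}

For $x\in H^1(A(\CC),\QQ)$, let $\Co(x)\subset\CC$ be the $k$-span of the coordinates of $x$ in a basis of $H^1_{\dR}(A/k)$, and set
\[
\delta(x):=\dim_k\big(k+\Co(x)\big).
\]
We call $x$ \emph{non-degenerate} if its restriction to every non-zero abelian subvariety is non-zero.

\begin{lemma}\label{L:dual}
If $\gamma$ generates $A$, then there is a non-degenerate class $x$ with $\dim_k(k\pi+\Per(\gamma))=\delta(x)$.
\end{lemma}

\begin{proof}
Define $x$ by $\langle x,\omega\rangle_{\mathrm B}=\omega(\gamma)$ for all $\omega$. By \eqref{E:Riemann}, we have $\Per(\gamma)=\pi\Co(x)$. Up to a rational factor, $x$ is the pairing with $\gamma$ under the Riemann form. Hence $x$ vanishes on an abelian subvariety $B$ exactly when $\gamma$ lies in the homology of the complementary abelian subvariety. This forces $B=0$.
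\end{proof}

\subsection{Theta functions and quasi-periodic functions}
Fix a symmetric very ample line bundle $\cL$ on $A$ and a $k$-basis $s_0,s_1,\dots$ of its sections with $s_0(0)\neq0$. Put $U_i:=\{s_i\neq0\}$. The functions $\varphi_i:=s_i/s_0$ generate the $k$-algebra $k[U_0]$, and we number them so that $\varphi_1,\dots,\varphi_g$ are algebraically independent.

Let $\theta_i$ be the canonical theta function of $s_i$ and write $\theta:=\theta_0$. The common factor of automorphy $a_\lambda$ of these functions satisfies
\begin{equation}\label{E:automorphy}
\theta_i(z+\lambda)=a_\lambda(z)\theta_i(z),\qquad |a_\lambda(z)|=e^{h(z+\lambda)-h(z)}\qquad(\lambda\in\Lambda),
\end{equation}
where $h$ is a positive definite real quadratic form on $\CC^g$.

\begin{lemma}\label{L:quasi}
For each $\xi\in H^1_{\dR}(A/k)$, there exist $v\in k^g$ and a complex affine function $l$ on $\CC^g$ such that $f:=l+\partial_v\theta/\theta$ satisfies
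\[
f(0)=0,\qquad \partial_if\in k[U_0]\quad(1\leq i\leq g),\qquad f(z+\lambda)=f(z)+\xi(\lambda)\quad(\lambda\in\Lambda).
\]
\end{lemma}

\begin{proof}
Represent $\xi$ by closed $k$-rational forms $\omega_i$ on $U_i$ and a \v{C}ech cocycle $(h_{ij})$ of functions with $\omega_i-\omega_j=dh_{ij}$. The map $\Lie A\to H^1(A,\mathcal O_A)$ sending $v$ to the class of $(\partial_v\log(s_i/s_j))$ is, up to sign, the differential of the isogeny attached to $\cL$. It is therefore bijective. After changing our representative by a coboundary, we may assume that $h_{ij}=\partial_v\log(s_i/s_j)$. The forms $\omega_i-d(\partial_v\theta_i/\theta_i)$ then glue to a holomorphic form on $A(\CC)$, which is $dl$ for an affine function $l$. We choose its constant term so that $f(0)=0$. The other two properties follow from $df=\omega_0$.
\end{proof}

\subsection{Tools from transcendence theory}
We use two published theorems. The first is Gelfond's criterion \cite{Gel60,Bro74}. The \emph{size} of a non-zero polynomial with integer coefficients is its total degree plus the logarithm of the sum of the absolute values of its coefficients.

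\begin{theorem}[Gelfond]\label{T:Gelfond}
Let $t\in\CC$ and let $(\sigma_L)$ be an increasing unbounded sequence of positive numbers with $\sigma_{L+1}/\sigma_L$ bounded. Suppose that for all large $L$ there is a non-zero $Q_L\in\ZZ[X]$ of size at most $\sigma_L$, and that $\sigma_L^{-2}\log|Q_L(t)|\to-\infty$. Then $t$ is algebraic.
\end{theorem}

The second is a special case of \cite[Th\'eor\`eme~2.1]{Phi86}.

\begin{theorem}[Philippon]\label{T:Philippon}
Let $G$ be a connected commutative complex algebraic group of dimension $d$, embedded in a projective space. There is a constant $C$ with the following property. Let $W\subset\Lie G$ be a subspace and let $\Sigma\subset G$ be a finite set containing $0$. Suppose that a homogeneous polynomial of degree $L$ is not identically zero on $G$ and vanishes to order at least $dT+1$ along $W$ at every sum of $d$ elements of $\Sigma$. Then there is a connected algebraic subgroup $G'\neq G$ such that, with $c:=\dim W/(W\cap\Lie G')$,
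\[
T^c\cdot\#\big((\Sigma+G')/G'\big)\leq C\,L^{d-\dim G'}.
\]
\end{theorem}

We also need the usual estimate for norms.

\begin{lemma}\label{L:norm}
Let $t\in\CC$ be transcendental and let $\mathbf a$ be a finite tuple of complex numbers algebraic over $\QQ(t)$. There is a constant $C$ with the following property. If $b\neq0$ is the value at $\mathbf a$ of an integer polynomial of size at most $\sigma$, where $\sigma\geq1$, then some non-zero $Q\in\ZZ[X]$ of size at most $C\sigma$ satisfies $|Q(t)|\leq e^{C\sigma}|b|$.
\end{lemma}

\begin{proof}
Fix a basis of $\QQ(t,\mathbf a)$ over $\QQ(t)$. Let $\Delta\in\ZZ[t]$ be a common denominator for the matrices of multiplication by the entries of $\mathbf a$. The matrix of $\Delta^{\lceil\sigma\rceil}b$ has entries in $\ZZ[t]$ of size $O(\sigma)$. Its determinant is a non-zero polynomial $Q(t)$ of size $O(\sigma)$. One of its eigenvalues is $\Delta^{\lceil\sigma\rceil}b$, and the others have absolute value at most $e^{O(\sigma)}$.
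\end{proof}

\section{Linear independence of periods}
Our goal in this section is to show that $\delta(x)\geq g+1$ for every non-degenerate class $x$ when $\trdeg_\QQ k\leq1$. Enlarging $k$ cannot increase $\delta(x)$, so we assume that $k$ contains a transcendental number $t$. The claim is trivial for $g=0$. We let $g\geq1$ and assume it in all smaller dimensions. We then fix a non-degenerate $x$ with $\delta(x)\leq g$, scaled so that $x(\Lambda)=\ZZ$, and we seek a contradiction.

\subsection{The space of auxiliary functions}
Choose a $k$-basis $\kappa_1,\dots,\kappa_r$ of $\Co(x)$ and write
\[
x=\kappa_1\xi_1+\cdots+\kappa_r\xi_r,\qquad\xi_j\in H^1_{\dR}(A/k).
\]
The classes $\xi_j$ are linearly independent because $\dim_k\Co(x)=r$. We put $\xi:=(\xi_1,\dots,\xi_r)$ and $\kappa\cdot y:=\sum\kappa_jy_j$ for $y\in\CC^r$. If $1\in\Co(x)$, we set $\epsilon:=1$ and let $\mathbf e\in k^r$ be the vector with $\kappa\cdot\mathbf e=1$. Otherwise we set $\epsilon:=0$ and $\mathbf e:=0$. Our assumption becomes
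\begin{equation}\label{E:assumption}
r+1-\epsilon=\delta(x)\leq g.
\end{equation}

For a large integer $L$, we put $\ell:=\lceil\log L\rceil$ and
\begin{equation}\label{E:parameters}
N:=\ell^{17},\qquad R:=L\ell^{-6},\qquad T:=L\ell,\qquad S:=NR^2=L^2\ell^5.
\end{equation}
All implied constants are independent of $L$ and of the auxiliary function.

Let $f_j=l_j+\partial_{v_j}\theta/\theta$ be the function attached to $\xi_j$ by Lemma~\ref{L:quasi}. On $\CC^g\times\CC^r$, with coordinates $(z,y)$, we consider the functions and operators
\[
u_j:=y_j+f_j(z),\qquad D_j:=y_j+l_j(z)+\partial_{v_j}\qquad(1\leq j\leq r).
\]
Derivatives are always taken in $z$ with $y$ fixed. The ring $k[U_0][u_1,\dots,u_r]$ is stable under $\partial_1,\dots,\partial_g$, and its elements are invariant under translation by the discrete group
\[
\Lambda':=\{(\lambda,-\xi(\lambda))\mid\lambda\in\Lambda\}.
\]
For any function $\psi$ we have
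\begin{equation}\label{E:operator}
D_j(\theta\psi)=\theta\cdot(u_j+\partial_{v_j})\psi.
\end{equation}
Hence, for $\beta\in\ZZ_{\geq0}^r$, the function
\[
W_\beta:=\theta^{-1}D_1^{\beta_1}\cdots D_r^{\beta_r}\theta
\]
lies in that ring, and it equals $y^\beta$ plus terms of smaller total degree in $y$.

Let $\mathfrak M$ be the set of monomials of degree less than $N$ in $\varphi_1,\dots,\varphi_g$. The functions
\[
\theta^N\mathfrak m\,W_\beta\qquad(\mathfrak m\in\mathfrak M,\ |\beta|\leq L)
\]
are entire. They are linearly independent over $\CC$, as one sees from their leading terms in $y$. We denote their $\CC$-span by $\cV$. Then $\dim\cV\gg N^gL^r$. Every $F\in\cV$ is a polynomial of degree at most $L$ in $y$ and satisfies
\begin{equation}\label{E:functional}
F(z+\lambda,y-\xi(\lambda))=a_\lambda(z)^NF(z,y)\qquad(\lambda\in\Lambda).
\end{equation}

\subsection{A zero estimate}
The induction hypothesis and \eqref{E:assumption} are used only in the following proposition.

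\begin{proposition}\label{P:zero}
Let $L$ be large and $0\neq F\in\cV$. Then there is an integer $0\leq n\leq R/4$ such that $z\mapsto F(z,n\mathbf e)$ vanishes to order at most $(g+r)T$ at $z=0$.
\end{proposition}

\begin{proof}
We first interpret $F$ algebraically. Let $G:=(\CC^g\times\CC^r)/\Lambda'$ with its projection $\pr:G\to A(\CC)$. The functions
\[
u_j^{(i)}:=y_j+l_j(z)+\partial_{v_j}\theta_i/\theta_i
\]
identify $\pr^{-1}(U_i)$ with $U_i\times\CC^r$, and the transition maps are translations by regular functions. With these charts, $G$ is the algebraic extension of $A_\CC$ by $\mathbb G_a^r$ attached to the classes $\xi_j$ (see \cite{Ser79}).

We complete the fibres to projective spaces, obtaining a $\mathbb P^r$-bundle $\overline G$ over $A_\CC$ with divisor at infinity $Z$. Fix $c_0\geq1$ such that $\mathcal M:=\pr^*\cL^{c_0}(Z)$ is very ample, and embed $G$ by $\mathcal M$. Formula \eqref{E:operator} also holds with $\theta_i$ and $u_j^{(i)}$ in place of $\theta$ and $u_j$. Since $\theta=\theta_i\cdot(s_0/s_i)$, it follows that $F/\theta_i^N$ is a polynomial of degree at most $L$ in the $u^{(i)}_j$ with coefficients regular on $U_i$. Thus $F$ is a section of $\pr^*\cL^N(LZ)$.

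Put $m:=\lfloor\sqrt{L/N}\rfloor$. Multiplication by $m$ induces affine isomorphisms between fibres. So it extends to $\overline G$, with $[m]^*Z=Z$. Moreover, $[m]^*\cL\cong\cL^{m^2}$. Therefore
\[
F^*(z,y):=\theta(z)^{c_0L-m^2N}F(mz,my)
\]
is a non-zero section of $\mathcal M^L$. For large $L$, it is the restriction of a homogeneous polynomial of degree $L$.

Suppose that the proposition fails. Let $\Sigma_0\subset G$ consist of the classes of $(0,n\mathbf e)$ for integers $0\leq n\leq R/(4(g+r))$, and let $\Sigma:=[m]^{-1}\Sigma_0$. By \eqref{E:functional}, the section $F^*$ satisfies the hypothesis of Theorem~\ref{T:Philippon} with $W:=\CC^g\times0$. Let $G'$ be the resulting subgroup and let $c$ be as in that theorem. The image $B:=\pr(G')$ is an abelian subvariety, and $Y_0:=G'\cap\CC^r$ is a linear subspace. Put $b:=\dim B$ and $u:=\dim Y_0$. Let $\epsilon':=0$ if $\mathbf e\in Y_0$, and $\epsilon':=1$ otherwise.

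The image of $\Sigma_0$ in $G/G'$ has $\gg R^{\epsilon'}$ elements. Since $G'$ is divisible, its full preimage under $[m]$ is the image of $\Sigma$. The kernel of $[m]$ on $G/G'$ has order $m^{2(g-b)}$. As $\dim G'=b+u$ and $L\ll m^2N$, Theorem~\ref{T:Philippon} gives
\begin{equation}\label{E:obstruction}
T^cR^{\epsilon'}\ll N^{g-b}L^{r-u}.
\end{equation}

Let $Y_1\supset Y_0$ be the image of $\Lie G'\subset\CC^g\times\CC^r$ in the second factor. Counting dimensions, we find
\begin{equation}\label{E:codim}
c=g-b-u+\dim Y_1.
\end{equation}
Let $\lambda\in\Lambda\cap\Lie B_\CC$ and choose $(\lambda,y)\in\Lie G'$. Its class in $G$ is that of $(0,y+\xi(\lambda))$. Hence $y+\xi(\lambda)\in Y_0$, and so $\xi(\lambda)\in Y_1$. Now consider
\[
\Xi:=\big\{(\phi(\xi_1|_B),\dots,\phi(\xi_r|_B))\ \big|\ \phi\in\Hom_k(H^1_{\dR}(B/k),k)\big\}\subset k^r.
\]
The vectors $\xi(\lambda)$ above span $\Xi\otimes\CC$. Thus $\Xi\subset Y_1$.

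If $B=A$, then $\Xi=k^r$ by the independence of the $\xi_j$. So $c=r-u$, and this number is positive because $G'\neq G$. Then \eqref{E:obstruction} gives $T\ll L$, which is false for large $L$.

Assume that $B\neq A$. The map $y\mapsto\kappa\cdot y$ is injective on $k^r$ and sends $\Xi$ onto $\Co(x|_B)$. It follows, for either value of $\epsilon$, that
\[
\delta(x|_B)=\dim_k(\Xi+k\mathbf e)+1-\epsilon.
\]
The class $x|_B$ is non-degenerate, so the induction hypothesis gives $\delta(x|_B)\geq b+1$. Hence
\[
\dim Y_1+\epsilon'\geq\dim_k(\Xi+k\mathbf e)\geq b+\epsilon.
\]
By \eqref{E:codim} and \eqref{E:assumption}, we obtain $c+\epsilon'\geq g+\epsilon-u\geq r-u+1$. Now \eqref{E:obstruction} and \eqref{E:parameters} give $L\ll\ell^{17g+6}$, which is again false for large $L$.
\end{proof}

\subsection{Construction of a small function}
We extend $x$ and $\xi$ from $\Lambda$ to $\RR$-linear maps $x:\CC^g\to\RR$ and $\xi:\CC^g\to\CC^r$. Then $\kappa\cdot\xi(z)=x(z)$. Since $x$ is rational, $\Lambda_0:=\Lambda\cap\Ker x$ is cocompact in the real hyperplane $\Ker x$. Fix $\mathbf e'\in\CC^r$ with $\kappa\cdot\mathbf e'=1$, taking $\mathbf e'=\mathbf e$ if $\epsilon=1$. We set
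\[
Y:=\{y\in\CC^r\mid\kappa\cdot y=0\},\qquad\eta(z):=x(z)\mathbf e'-\xi(z)\in Y.
\]

Fix linear coordinates $w_1,\dots,w_{r-1}$ on $Y$, and let $|\cdot|$ be the corresponding maximum norm. For a polynomial $P=\sum P_\beta w^\beta$ on $Y$ of degree at most $L$, we define $\|P\|:=\sum|P_\beta|L^{|\beta|}$. For $y\in Y$ we have
\begin{equation}\label{E:translation}
\|P(y+\cdot\,)\|\leq(1+|y|/L)^L\|P\|\leq e^{|y|}\|P\|.
\end{equation}
For $F\in\cV$, we put
\[
\nu_F(z):=e^{-Nh(z)}\,\|F(z,\eta(z)+\cdot\,)\|.
\]
By \eqref{E:automorphy} and \eqref{E:functional}, for $\lambda\in\Lambda$ we have
\begin{equation}\label{E:shift}
\nu_F(z+\lambda)=e^{-Nh(z)}\,\|F(z,x(\lambda)\mathbf e'+\eta(z)+\cdot\,)\|.
\end{equation}
In particular, $\nu_F$ is $\Lambda_0$-periodic and is bounded by a polynomial in $|x(z)|$. Hence the continuous function
\[
\mu_F(z):=e^{-Nx(z)^2}\nu_F(z)
\]
attains its maximum on $\CC^g$. The next lemma is a variant of the usual sampling inequality in Fock spaces.

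\begin{lemma}\label{L:sampling}
There is a constant $c_1>0$, independent of $L$ and $F$, with the following property. If $\mu_F$ attains its maximum at $z_0$, then $\mu_F(z_0+\zeta)\geq c_1\mu_F(z_0)$ for all $|\zeta|\leq c_1N^{-1/2}$.
\end{lemma}

\begin{proof}
The function $q:=h+x^2$ is a real quadratic form. Every real linear form on $\CC^g$ is the real part of a complex linear form. So there is a $\CC$-linear $l$ with
\[
q(z_0+\zeta)=q(z_0)+\mathrm{Re}\,l(\zeta)+q(\zeta).
\]
Consider the holomorphic function
\[
\Phi(\zeta):=e^{-Nq(z_0)-Nl(\zeta)}F(z_0+\zeta,\eta(z_0)+\cdot\,),
\]
with values in our normed space of polynomials. It satisfies $\|\Phi(0)\|=\mu_F(z_0)$. On the ball $|\zeta|\leq N^{-1/2}$, both $Nq(\zeta)$ and $\eta(\zeta)$ are bounded. Thus \eqref{E:translation} gives
\[
\mu_F(z_0+\zeta)\ll\|\Phi(\zeta)\|\ll\mu_F(z_0+\zeta)\leq\|\Phi(0)\|
\]
on this ball. The Schwarz lemma then yields $\|\Phi(\zeta)-\Phi(0)\|\ll N^{1/2}|\zeta|\,\|\Phi(0)\|$. If $N^{1/2}|\zeta|$ is below a suitable constant, we get $\|\Phi(\zeta)\|\geq\frac12\|\Phi(0)\|$, and the lemma follows.
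\end{proof}

We call $F\in\cV$ \emph{admissible} if
\[
F=\theta^N\sum_{0\leq i<L}\ \sum_{\mathfrak m\in\mathfrak M}\ \sum_{|\beta|\leq L}p_{i,\mathfrak m,\beta}\;t^i\,\mathfrak m\,W_\beta
\]
with integers $|p_{i,\mathfrak m,\beta}|\leq e^L$. Since $t$ is transcendental, $F$ is zero only if all of these integers are zero.

\begin{lemma}\label{L:growth}
If $F$ is admissible, then $\nu_F(z)\leq e^{O(L\ell)}(1+|x(z)|)^L$ for all $z\in\CC^g$.
\end{lemma}

\begin{proof}
Fix a polydisc $\mathbb D\subset\CC^g$ containing a fundamental domain for $\Lambda$. Start from the polydisc whose radii are larger by $1$, and shrink the radii by $1/L$ at each application of an operator $D_j$. By Cauchy's inequality, each step multiplies the supremum in $z$ by at most $\max_j|y_j|+O(L)$. Hence
\[
|F(z,y)|\leq e^{O(L)}\big(L+\max_j|y_j|\big)^L\qquad(z\in\mathbb D,\ y\in\CC^r).
\]
Cauchy's inequality also gives $\|P\|\leq(L+1)^{r-1}\sup_{|w|\leq L}|P(w)|$. Now write an arbitrary $z$ as $z'+\lambda$ with $z'\in\mathbb D$ and $\lambda\in\Lambda$. Then $|x(\lambda)|\leq|x(z)|+O(1)$, and \eqref{E:shift} gives the result.
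\end{proof}

\begin{proposition}\label{P:small}
For large $L$, there is a non-zero admissible $F$ such that $\nu_F(z)\leq e^{-S/4}$ whenever $|x(z)|\leq R/2$.
\end{proposition}

\begin{proof}
The slab $|x(z)|\leq R$ has real dimension $2g$, and it is covered by $O(R)$ unit balls modulo $\Lambda_0$. So there is a set $\cN\subset\CC^g$ with $\#\cN\ll N^gR$ such that every point of the slab is within $c_1N^{-1/2}$ of $\cN+\Lambda_0$.

For $z\in\cN$ and a monomial $w^\beta$ of degree at most $L$, take the coefficient of $w^\beta$ in $F(z,\eta(z)+\cdot\,)$ and multiply it by $e^{-Nh(z)}L^{|\beta|}$. This defines $J\ll N^gRL^{r-1}$ linear forms on $\cV$. By Lemma~\ref{L:growth}, their values on admissible functions have absolute value at most $e^S$. We cover the disc of radius $e^S$ by at most $e^{7S}$ squares of side $e^{-2S}$. By \eqref{E:parameters},
\[
7SJ\ll N^gL^{r-1}\cdot NR^3=N^gL^{r+2}/\ell.
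\]
On the other hand, the number of admissible functions with non-negative $p_{i,\mathfrak m,\beta}$ has logarithm at least $L^2\dim\cV\gg N^gL^{r+2}$. For large $L$, two of them thus give values in the same square for each of the $J$ forms. Their difference $F$ is non-zero and admissible, and
\[
\nu_F(z)\leq2(L+1)^{r-1}e^{-2S}\leq e^{-S}\qquad(z\in\cN+\Lambda_0).
\]

Let $\mu_F$ attain its maximum at $z_0$, and put $s:=|x(z_0)|$. If $s\leq R$, then Lemma~\ref{L:sampling} gives $\mu_F(z_0)\leq c_1^{-1}e^{-S}$. If $s>R$, then Lemma~\ref{L:growth} gives
\[
\log\mu_F(z_0)\leq O(L\ell)+Ls-Ns^2\leq-S/2,
\]
because $NR=L\ell^{11}$. In both cases $\mu_F\leq e^{-S/2}$ everywhere. It remains to note that $Nx(z)^2\leq S/4$ when $|x(z)|\leq R/2$.
\end{proof}

\subsection{Proof of the main theorem}
We can now complete the induction. By Lemma~\ref{L:dual}, the following statement implies Theorem~\ref{T:main}.

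\begin{theorem}\label{T:dual}
Assume that $\trdeg_\QQ k\leq1$. Then every non-degenerate $x\in H^1(A(\CC),\QQ)$ satisfies $\delta(x)\geq g+1$.
\end{theorem}

\begin{proof}
We keep the assumptions made at the beginning of this section. Let $F$ be given by Proposition~\ref{P:small} and put $F_0:=F/\theta^N$. Since $\theta(0)\neq0$, Proposition~\ref{P:zero} provides an integer $0\leq n\leq R/4$ and a multi-index $\alpha$ with $|\alpha|\leq(g+r)T$ such that
\[
b_L:=(\partial^\alpha F_0)(0,n\mathbf e)\neq0.
\]

We first bound $|b_L|$. If $\epsilon=1$, choose $\lambda\in\Lambda$ with $x(\lambda)=n$. If $\epsilon=0$, take $\lambda=0$. In both cases $x(\lambda)\mathbf e'=n\mathbf e$. For $|\zeta|\leq1$ and large $L$, we have $|\eta(\zeta)|\leq L$ and $|x(\zeta+\lambda)|\leq R/2$. Evaluating the polynomial in \eqref{E:shift} at $-\eta(\zeta)$, we obtain
\[
e^{-Nh(\zeta)}|F(\zeta,n\mathbf e)|\leq\nu_F(\zeta+\lambda)\leq e^{-S/4}.
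\]
Cauchy's inequality on a fixed polydisc about $0$, on whose closure $\theta$ has no zero, now gives
\begin{equation}\label{E:upper}
\log|b_L|\leq-S/4+O(N+T\log T)\leq-L^2\ell^5/5.
\end{equation}

Next we bound the size of $b_L$. Express each $\partial_i\varphi_j$ and each $\partial_if_j$, once and for all, as a polynomial over $k$ in the functions $\varphi_1,\varphi_2,\dots$. Let $\mathbf a$ be a finite tuple in $k$ containing the coefficients of these polynomials, the values $\varphi_j(0)$, the coordinates of $\mathbf e$ and of the $v_j$, and $t$. We regard the entries of $\mathbf a$ and the $\varphi_j$ and $u_j$ as variables. Each $\partial_i$ then lifts to a derivation of the polynomial ring over $\ZZ$ in these variables.

On a polynomial of degree $d$, each operator $\partial_i$ or $u_j+\partial_{v_j}$ raises the degree by $O(1)$ and multiplies the sum of the absolute values of the coefficients by $O(d+1)$. By \eqref{E:operator}, the function $\partial^\alpha(t^i\mathfrak mW_\beta)$ is obtained from $1$ by $O(T)$ such operations and one multiplication by a monomial of degree $O(L)$. To get $b_L$, we sum $L^{O(1)}$ such terms with integer coefficients of absolute value at most $e^L$, and we substitute $\varphi_j(0)$ for $\varphi_j$ and $n\mathbf e$ for $(u_1,\dots,u_r)$. Hence $b_L$ is the value at $\mathbf a$ of an integer polynomial of size $O(T\log T)=O(L\ell^2)$.

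The entries of $\mathbf a$ are algebraic over $\QQ(t)$. By Lemma~\ref{L:norm} and \eqref{E:upper}, for every large $L$ there is a non-zero $Q_L\in\ZZ[X]$ of size $O(L(\log L)^2)$ with
\[
\log|Q_L(t)|\leq-L^2(\log L)^5/6.
\]
Theorem~\ref{T:Gelfond} shows that $t$ is algebraic. This contradiction finishes the proof.
\end{proof}

\section{Algebraic independence of periods and special values}

\subsection{Periods of the first kind}
To use all cycles of $A$ at once, we apply Theorem~\ref{T:main} to an abelian subvariety of $A^{2g}$. Assume that $g\geq1$, and put
\[
\cD:=\End(A)\otimes\QQ,\qquad H:=H_1(A(\CC),\QQ),\qquad V:=H^0(A,\Omega^1_{A/k}).
\]
Since $\cD\otimes k$ is semisimple, $V$ has a $\cD$-stable complement $V'$ in $H^1_{\dR}(A/k)$. We set
\[
d_0:=\dim_k\End_{\cD\otimes k}(V),\qquad d_1:=\dim_k\Hom_{\cD\otimes k}(V',V).
\]

\begin{lemma}\label{L:dimension}
Let $\gamma_1,\dots,\gamma_{2g}$ be a basis of $H$, and let $B\subset A^{2g}$ be the smallest abelian subvariety whose rational homology contains $\gamma:=(\gamma_1,\dots,\gamma_{2g})$. Then $\dim B=d_0+d_1$. Moreover, if $d_0=1$, then $A$ is exceptional.
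\end{lemma}

\begin{proof}
Identify $H^{2g}$ with $\End_\QQ(H)$ through $\phi\mapsto(\phi\gamma_j)_j$. By Poincar\'e's reducibility theorem, the homology of $B$ is the common kernel of the homomorphisms $A^{2g}\to A$ which vanish on $B$. These correspond to the relations $\sum a_j\gamma_j=0$ with $a_j\in\End(A)$. A map $\phi$ preserves all such relations exactly when it is $\cD$-linear. So $2\dim B=\dim_\QQ\End_\cD(H)$.

We compute this dimension on $V\oplus V'$. By the Hodge decomposition, the $\cD$-module $V'\otimes\CC$ is the complex conjugate of $V\otimes\CC$. Hence both diagonal blocks contribute $d_0$. By semisimplicity, the other two blocks both contribute $d_1$. This proves the first assertion.

If $d_0=1$, then $V$ is irreducible. Hence $A$ is isogenous to a power of a simple abelian variety $A_0$, and $\Lie A_0$ is irreducible under $\End(A_0)\otimes k$. Let the division algebra $\End(A_0)\otimes\QQ$ have dimension $n^2$ over its centre, and let the centre have degree $f$. Irreducibility gives $\dim A_0=n$. As $n^2f$ divides $2\dim A_0$, we have either $n=1$, or $n=2$ and $f=1$. Thus $A$ is exceptional.
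\end{proof}

\begin{lemma}\label{L:span}
Let $c\in\CC^\times$ and suppose that all periods of the forms in $V$ lie in $kc$. Then all periods of $H^1_{\dR}(A/k)$ lie in $kc+k\pi c^{-1}+X$ for some $k$-subspace $X\subset\CC$ with $\dim_kX\leq d_1$.
\end{lemma}

\begin{proof}
By assumption, $V_{\mathrm B}:=c^{-1}V$ is a $k$-subspace of $H^1(A(\CC),\QQ)\otimes k$. It is $\cD$-stable and maximal isotropic. Choose a $\cD$-stable complement $V'_{\mathrm B}$. For $\omega'\in V'$, write
\[
\omega'=\phi(\omega')+\phi'(\omega'),\qquad\phi(\omega')\in V_{\mathrm B}\otimes\CC,\quad\phi'(\omega')\in V'_{\mathrm B}\otimes\CC.
\]
For $\omega\in V$, formula \eqref{E:Riemann} gives
\[
\langle c^{-1}\omega,\phi'(\omega')\rangle_{\mathrm B}=2\pi ic^{-1}\langle\omega,\omega'\rangle_{\dR}\in k\pi c^{-1}.
\]
The pairing between $V_{\mathrm B}$ and $V'_{\mathrm B}$ is perfect, so $\phi'(\omega')\in\pi c^{-1}V'_{\mathrm B}$. Finally, $\phi$ belongs to $\Hom_{\cD\otimes k}(V',V_{\mathrm B})\otimes_k\CC$. We let $X$ be the span of its $d_1$ coordinates in a $k$-basis of $\Hom_{\cD\otimes k}(V',V_{\mathrm B})$.
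\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:firstkind}]
Suppose that one of the three fields has transcendence degree at most one, and let $k$ be its algebraic closure in $\CC$. Lemma~\ref{L:span} applies with $c=1$ or $c=\pi$. Let $B$ and $\gamma$ be as in Lemma~\ref{L:dimension}. Every de Rham class on $B$ is the restriction of a class on $A^{2g}$. Therefore
\[
k\pi+\Per(\gamma)\subset k+k\pi+X.
\]
Since $\gamma$ generates $B$, Theorem~\ref{T:main} gives
\[
d_0+d_1+1\leq\dim_k(k+k\pi)+d_1.
\]
As $d_0\geq1$, this forces $\pi\notin k$ and $d_0=1$. The first condition rules out the field $k_0(\Omega,\pi)$. The second shows that $A$ is exceptional.
\end{proof}

\begin{example}
Applying Theorem~\ref{T:firstkind} to the product of the curves $y^2=x^3-x$ and $y^2=x^3-1$, we see that
\[
\Gamma(1/4)^2/\sqrt\pi\qquad\text{and}\qquad\Gamma(1/3)^3/\pi
\]
are algebraically independent. The Jacobian of $y^5=x(1-x)$ is simple, with endomorphism algebra $\QQ(e^{2\pi i/5})$. It gives the algebraic independence of the beta values $B(1/5,1/5)$ and $B(2/5,2/5)$.
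\end{example}

\subsection{Special values of modular forms}
We now specialize to elliptic curves and their products.

\begin{proof}[Proof of Theorem~\ref{T:modular}]
For $\tau\in\cH$, let $A_\tau$ be the elliptic curve
\[
y^2=4x^3-\frac{E_4(\tau)}{12}x+\frac{E_6(\tau)}{216}.
\]
The period lattice of $dx/y$ is $2\pi i(\ZZ+\ZZ\tau)$. Part (2) is thus the first assertion of Theorem~\ref{T:firstkind} for $A_\tau$. In part (1), the curves $A_{\tau_1}$ and $A_{\tau_2}$ are not isogenous. So their product is not exceptional, and the assertion on $k_0(\pi^{-1}\Omega)$ gives the result.

For part (3), let $\Delta$ be the discriminant form and let $w_i\neq0$ be the weight of $f_i$. The modular function $f_i^{12}/\Delta^{w_i}$ is algebraic over $\oQ(j)$, and $j(\alpha_i)$ is algebraic. Hence $f_i(\alpha_i)^{12}/\Delta(\alpha_i)^{w_i}\in\oQ^\times$. Since $E_4^3=j\Delta$ and $E_6^2=(j-1728)\Delta$, the numbers $\alpha_i$, $E_4(\alpha_i)$ and $E_6(\alpha_i)$ are algebraic over $\QQ(f_i(\alpha_i))$. Points in the same $\GL_2^+(\QQ)$-orbit generate the same field, so part (1) applies.
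\end{proof}

\subsection{Period symbols}
Let $M\subset\CC$ be a CM field which is Galois over $\QQ$, with group $\cG$ and complex conjugation $\rho$. Let $K\subset M$ be a CM subfield of degree $2n$ and put $\cG_K:=\Gal(M/K)$. We write $a\sim b$ if $a/b\in\oQ^\times$, and we identify a set of embeddings with its formal sum.

We recall the following from \cite[\S32]{Shi98} (see also \cite[\S1.1]{BCPW22}). The period symbol is a bilinear map $p_M:\ZZ[\cG]\times\ZZ[\cG]\to\CC^\times/\oQ^\times$. For $s\in\cG$, it satisfies
\begin{equation}\label{E:symbols}
\begin{gathered}
p_M(s\rho,\Psi)\sim p_M(s,\Psi\rho)\sim p_M(s,\Psi)^{-1},\\
p_M(s,\Psi)\sim p_M(\id,\Psi s^{-1}),\qquad p_M(s,\cG_K)\sim p_K(s|_K,\id).
\end{gathered}
\end{equation}
For a CM type $\Psi\subset\cG$, we put
\[
P(\Psi):=\begin{cases}\pi\,p_M(\id,\Psi)&\text{if }\id\in\Psi,\\ p_M(\id,\Psi)&\text{otherwise.}\end{cases}
\]
Then $P(\Psi)P(\Psi\rho)\sim\pi$. If $A_\Psi$ is an abelian variety over $\oQ$ of type $(M,\Psi)$, then the periods of an algebraic de Rham class on which $M$ acts through $s$ lie in $\oQ\,P(\Psi s^{-1})$. For $s\in\Psi$ this is the defining property of $p_M$, and for $s\notin\Psi$ it follows from \eqref{E:Riemann}.

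Let $\mathfrak S$ be the set of CM types which are unions of cosets $\cG_Ks$. It has $2^n$ elements.

\begin{theorem}\label{T:CM}
Let $\Psi,\Psi'\in\mathfrak S$ and assume that $\Psi\setminus\Psi'$ is a single coset of $\cG_K$. Then $P(\Psi)$ and $P(\Psi')$ are algebraically independent, and so are $P(\Psi)/\pi$ and $P(\Psi')/\pi$.
\end{theorem}

\begin{proof}
The group $\cG$ acts on $\mathfrak S$ by right translation. By the theory of complex multiplication \cite[\S\S6--8]{Shi98}, each $A_\Phi$ is isogenous to a power of a simple abelian variety whose dimension is half the size of the orbit of $\Phi$. Different orbits give non-isogenous simple varieties. Let $A$ be the product of these simple varieties over the orbits in $\mathfrak S$. Then $\dim A=2^{n-1}$. A cycle $\gamma$ with non-zero components generates $A$, and its periods lie in the $\oQ$-span of the numbers $P(\Phi)$ with $\Phi\in\mathfrak S$.

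Let $k$ be an algebraically closed field of transcendence degree at most one containing $P(\Psi)/P(\Psi')$. Exchanging the coset $\Psi\setminus\Psi'$ with its conjugate divides $\mathfrak S$ into $2^{n-1}$ pairs. By bilinearity, the quotient of the two values of $P$ on each pair lies in $k$. Thus the space $X:=\sum_{\Phi\in\mathfrak S}kP(\Phi)$ has dimension at most $\dim A$, and it contains $\Per(\gamma)$. Theorem~\ref{T:main} shows that $\pi\notin X$.

If either pair in the statement were algebraically dependent, we could choose $k$ to contain that pair. In the first case $\pi\in kP(\Psi\rho)$, and in the second case $\pi\in kP(\Psi)$. Both contradict $\pi\notin X$.
\end{proof}

\begin{remark}\label{R:sharp}
In the above proof, take $k$ to be the algebraic closure of $\QQ(P(\Psi)/P(\Psi'))$. Then $\dim_k(k\pi+\Per(\gamma))\leq\dim A+1$. Hence equality occurs in Theorem~\ref{T:main} for $g=2^{n-1}$, for every $n\geq1$.
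\end{remark}

\begin{proof}[Proof of Theorem~\ref{T:Shimura}]
Let $K$ be quartic, with embeddings $\id$, $\sigma$ and their complex conjugates. Conjugating the first argument of $p_K$ inverts its value. So it suffices to show that $p_K(\id,\id)$ and $p_K(\sigma,\id)$ are algebraically independent. Let $M$ be the Galois closure of $K$ and choose $s\in\cG$ with $s^{-1}|_K=\sigma$. The types $\Psi:=\cG_K\cup\cG_Ks$ and $\Psi':=\cG_K\cup\cG_Ks\rho$ satisfy the hypothesis of Theorem~\ref{T:CM}. By \eqref{E:symbols},
\[
P(\Psi)/\pi\sim p_K(\id,\id)\,p_K(\sigma,\id),\qquad P(\Psi')/\pi\sim p_K(\id,\id)/p_K(\sigma,\id).
\]
These two numbers are algebraically independent, and the theorem follows.
\end{proof}

\end{document}
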